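\documentclass[10pt,a4paper]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\def\eps{\varepsilon}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cT{{\mathcal T}}
\def\ZZ{{\mathbb Z}}

\title{Four-Coloring All but $O(g)$ Vertices of a Graph of Genus $g$\\ in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Four Color Theorem, together with its linear-time algorithm, to all surfaces. Every graph of Euler genus $g$ becomes 4-colorable after deleting $O(g)$ vertices, and for fixed $g$ the vertices and the coloring can be found in linear expected time. Both bounds are optimal up to constant factors. This solves a problem of Albertson from 1981, who asked for any bound that depends only on the surface.

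We build on the theorem of Inoue et al.\ that planar triangulations have linearly many reducible configurations or obstructing cycles. From it we derive a form of reducibility that applies to graphs that are not triangulated, so that a graph can be taken apart without adding edges along the way. A piece that cannot be colored then stays in the surface as a hole, and all such holes can be compared in a single coloring. Kempe chains can cross at only $O(g)$ of them.
\end{abstract}

\section{Introduction}

The Four Color Theorem (4CT) says that every planar graph is 4-colorable. It was proved by Appel and Haken \cite{AH}, and again by Robertson, Sanders, Seymour, and Thomas \cite{RSST}, whose proof gives a quadratic algorithm. Inoue, Kawarabayashi, Miyashita, Mohar, Thomassen, and Thorup recently reduced the time to $O(n\log n)$ \cite{near} and then to $O(n)$ \cite{linear}. With the time settled, what remains is the hypothesis of planarity.

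On other surfaces four colors do not suffice, even when all short cycles are contractible \cite{Fisk,MT}. In 1981, Albertson \cite{Alb} asked whether every graph on a fixed surface can be made 4-colorable by deleting a bounded number of vertices. We answer this with the best possible dependence on the surface, while keeping the time linear:

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every graph $G$ of Euler genus at most $g$ has a set $X$ of at most $Cg$ vertices for which $G-X$ is 4-colorable. For every fixed $g$, such a set and a 4-coloring of $G-X$ can be found in $O(n)$ expected time, where $n$ is the order of $G$.
\end{thm}

The output is always correct; randomness only affects the running time. The order of the bound on $|X|$ cannot be improved, since $g$ disjoint copies of $K_5$ have Euler genus $g$ and require $g$ deletions. For $g=0$ the theorem is the result of \cite{linear}, which we use as a subroutine.

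Earlier bounds grow with $n$. Deleting a planarizing set gives $|X|=O(\sqrt{gn})$ \cite{DV}. Nakamoto and Ozeki \cite{NO} showed that graphs of large representativity on an orientable surface have a 5-coloring with a color class of size at most $\eps n$. The authors of \cite{near} point out that their configurations should be useful on other surfaces, and in their final section they say that they expect to solve Albertson's problem in a future paper. They state no bound or running time, and we know of no proof that has appeared.

The algorithm of \cite{near} removes many configurations, triangulates, recurses, and puts the configurations back using Kempe changes. On a surface, Kempe chains may cross at a configuration, and then it may be impossible to put it back. This affects only $O(g)$ configurations at a time, but there are $\Theta(\log n)$ levels of recursion. Our main contribution is a way to keep the losses of different levels from adding up.

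\paragraph{What we take from earlier work.}
The computer-assisted results that we use are stated in Section~\ref{sec:planar}. We need no new computer checks. Consistent sets and the analysis of rings of length at most five go back to Birkhoff \cite{Bir}; see also \cite{RSST}. Serving many configurations with the same random Kempe changes is an idea from \cite{near}. Saving a logarithmic factor on Kempe changes by divisions and tabulation is an idea from \cite{linear}.

\paragraph{Preliminaries.}
Graphs are simple unless they arise by contraction. Two sets of vertices \emph{touch} if they intersect or are joined by an edge. A surface $\Sigma$ is closed and connected, and its Euler genus is $\dim H_1(\Sigma;\ZZ_2)$. An embedding orders the edges around each vertex and so defines facial walks. Gluing a disk to every facial walk of a connected subgraph gives the \emph{own surface} of that subgraph. For disjoint subgraphs, the Euler genera of their own surfaces sum to at most that of $\Sigma$. See \cite{MT} for background.

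For fixed $g$, an embedding can be found in linear time \cite{Moh}. Our model is the word RAM with $\Theta(\log n)$-bit words and access to random words. Constants in running times may depend on $g$. The constants in bounds on $|X|$ do not.

\section{The planar case (high level description)}\label{sec:planar}

A \emph{pairing} splits the four colors into two pairs. Given a coloring and a pairing, a \emph{Kempe chain} is a component of the subgraph induced by the colors of one pair. A \emph{Kempe change} swaps the two colors on some of these chains.

Let $R$ be a cyclically ordered set. A partition of $R$ is \emph{non-crossing} if no four elements, in cyclic order, alternate between two distinct parts.

\begin{dfn}
A non-empty set $\cC$ of maps $R\to\{1,2,3,4\}$ is \emph{consistent} if for every $c\in\cC$ and every pairing there is a non-crossing partition of $R$ such that each part uses colors from only one pair, and swapping the colors on any union of parts gives a member of $\cC$.
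\end{dfn}

A consistent set is closed under permutations of the colors.

A \emph{configuration} $Y$ is a connected near-triangulation with prescribed degrees. Its \emph{free completion} surrounds it by a new cycle, joined to $Y$ so as to give a triangulated disk with these degrees. If $Y$ is induced in a triangulation, then the free completion maps into the triangulation, preserving the order of the edges at each vertex of $Y$. Vertices of the surrounding cycle may be identified by this map.

The configuration is \emph{D-reducible} if every consistent set of proper colorings of the surrounding cycle has a member that extends to the free completion. This is the classical definition \cite{RSST}, and it is the property verified by the program in \cite[Appendix A.1]{near}. A cycle in a planar triangulation is \emph{obstructing} if it has length 3 or 4 and each side contains a vertex, or length 5 and each side contains at least two vertices.

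\begin{thm}[{\cite[Lemma 3.2 and Corollary 3.4]{near}}]\label{thm:near}
There are $\eps_0>0$ and a finite set $\cD$ of D-reducible configurations such that every planar triangulation of sufficiently large order $n$ contains either $\eps_0n$ pairwise non-touching induced configurations from $\cD$, or $\eps_0n$ pairwise non-touching obstructing cycles. The surrounding cycles of the members of $\cD$ have length at most 18, and the members with a single vertex have degree 3 or 4.
\end{thm}

\begin{thm}[\cite{linear}]\label{thm:linear}
A planar graph can be 4-colored in linear time.
\end{thm}

\begin{thm}[Inoue, Kawarabayashi, Miyashita, Mohar, and Sonobe \cite{proj}]\label{thm:proj}
Every cyclically 4-edge-connected cubic graph in the projective plane, other than the Petersen graph, is 3-edge-colorable.
\end{thm}

We also need separators. The \emph{expansion} $H^\circ$ of an embedded graph $H$ replaces each vertex by a path with one \emph{node} for each incident edge, in their order around the vertex. An isolated vertex becomes one node. The expansion lies in the same surface and has maximum degree at most 3.

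\begin{lem}[Aleksandrov and Djidjev \cite{AD}]\label{lem:division}
Let $H$ be embedded in a surface of Euler genus $g$, let $H^\circ$ have $N$ nodes, and let $r\ge1$. In linear time we can delete $O(N/\sqrt r+\sqrt{gN})$ edges from $H^\circ$ so that every component has at most $r$ nodes.
\end{lem}

The result in \cite{AD} deletes vertices, which is equivalent when degrees are bounded. For a non-orientable surface, apply it to the orientable double cover and project the separator.

\section{Our results (high level description)}\label{sec:results}

We first define reducibility for graphs that need not be triangulated. Let $H$ be an embedded graph, let $H[Z]$ be connected, and let $N(Z)$ be the set of neighbors of $Z$ outside $Z$. Contracting a spanning tree of $H[Z]$ gives a single vertex, possibly with loops, and a cyclic order of the edge ends at this vertex.

A \emph{ring} of $Z$ is a set of edges from $Z$ to $N(Z)$, taken in this cyclic order. Their endpoints in $N(Z)$ are the \emph{ends} of the ring. A coloring of the ends colors each edge of the ring by the color of its end. We call this ring coloring \emph{proper} if it comes from a proper coloring of the subgraph of $H$ induced by the ends.

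A \emph{frame} of $Z$ consists of a spanning tree and either one ring, or two rings that are separated in the cyclic order by the two ends of a loop. We require that the rings have at most 18 edges in total and that every vertex of $N(Z)$ is an end.

\begin{dfn}\label{dfn:red}
The set $Z$ is \emph{reducible in $H$} if it has a frame with the following property. Let $U\subseteq N(Z)$ contain no common end of two rings. Keep only the ring edges with their end in $U$, and choose for each ring any consistent set of proper colorings. Then $Z\cup U$ can be colored so that every edge of $H[Z\cup U]$ meeting $Z$ is properly colored, and each ring gets a coloring from its chosen set.
\end{dfn}

A reducible set stays reducible when vertices outside it are deleted.

A graph in a surface other than the sphere is \emph{prepared} if
\begin{itemize}
\item[(P1)] every cycle of length at most 4 bounds a disk with no vertex in its interior, and
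\item[(P2)] every face that is a disk bounded by a 4-cycle is incident with a vertex of degree at most 4.
\end{itemize}
Our first result extends Theorem~\ref{thm:near} to all induced subgraphs of a prepared graph. It has no outcome with obstructing cycles.

\begin{thm}\label{thm:many}
There are absolute constants $C_0,r,\eps>0$ such that the following holds. Let $H$ be an induced subgraph of a prepared graph in a surface of Euler genus $g$. If $H$ has $m\ge C_0g$ vertices, then it has at least $\eps m$ pairwise non-touching reducible sets, each with at most $r$ vertices. They can be found in $O(m)$ time.
\end{thm}

A \emph{layered graph} is an embedded graph whose vertices are partitioned into a \emph{core} and a family of \emph{clusters}. Each cluster has a \emph{layer} in $\{1,\dots,L\}$, and clusters in the same layer do not touch. Each cluster $Z$ is required to be reducible in the subgraph induced by $Z$, the core, and the clusters in higher layers. Its neighbors in this subgraph are its \emph{upper neighbors}; there are at most 18 of them. In our second result, the bound does not depend on $L$.

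\begin{thm}\label{thm:extend}
There is an absolute constant $c$ such that the following holds with $q=cg$. If a layered graph in a surface of Euler genus $g\ge1$ has a 4-colorable core, then deleting at most $2q$ clusters leaves a 4-colorable graph.
\end{thm}

Two lemmas reduce the general case to prepared graphs.

\begin{lem}\label{lem:width}
From a graph embedded in a surface of Euler genus $g$ we can delete, in linear time, at most $16g$ vertices so that no component has a non-contractible cycle of length at most 8 in its own surface.
\end{lem}

\begin{lem}\label{lem:prepare}
Let $G$ be connected. Suppose that its own surface is not the sphere, and that all cycles of length at most 8 are contractible in it. In linear time we can find a set $I\subseteq V(G)$ and a prepared graph $G'$ obtained from $G-I$ by adding edges, such that each component of $G[I]$ lies inside a disk bounded by a cycle of $G-I$ of length at most 4.
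\end{lem}

\subsection{Deleting $O(g)$ vertices}\label{sec:existence}

We now derive the first statement of Theorem~\ref{thm:main} from these results. Apply Lemma~\ref{lem:width} and treat the components separately. Those whose own surface is the sphere are colored by the 4CT. Let $G$ be one of the others, with own surface of Euler genus $g$, and take $I$ and $G'$ from Lemma~\ref{lem:prepare}.

Starting with $G'$, repeatedly remove the sets given by Theorem~\ref{thm:many}. The sets removed in the $i$th round form layer $i$. After $O(\log n)$ rounds fewer than $C_0g$ vertices remain, and we put them in $X$. The rest of $G'$ is a layered graph with empty core. By Theorem~\ref{thm:extend} it is 4-colorable after we move at most $2qr$ more vertices to $X$.

Next drop the edges added in Lemma~\ref{lem:prepare}. Let the colored vertices be the core, and let the components of $G[I]$ form a single layer. By (P1), each of them has all its neighbors on the cycle around it, so it is reducible by Lemma~\ref{lem:disk} below. Theorem~\ref{thm:extend} colors the core and all but $2q$ of these components. Put the at most $8q$ neighbors of the remaining ones in $X$, and color those components by the 4CT.

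We have deleted $O(g)$ vertices of $G$, and summing over the components gives the bound.

\paragraph{Why do we avoid triangulating during the recursion?}
Suppose that a cluster cannot be colored. We leave it as a hole and go on to the lower layers. If we disregard its edges to these layers, then it is still a reducible set, drawn in the same surface. So holes from all layers take part in the same count of crossings. This fails if the reducibility of a hole depends on auxiliary edges, because these edges cross the lower layers.

\paragraph{Organization of the rest of the paper.}
Sections~\ref{sec:short}--\ref{sec:many} prove Theorem~\ref{thm:many}. Section~\ref{sec:prepare} proves Lemmas~\ref{lem:width} and~\ref{lem:prepare}, and Section~\ref{sec:kempe} proves Theorem~\ref{thm:extend}. Sections~\ref{sec:fast} and~\ref{sec:overall} give the linear running time.

\section{Extending colorings across short cycles}\label{sec:short}

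In this section $R$ is a set of at most five vertices on the boundary of a disk, and $\cC$ is a consistent set on $R$. If $|R|=5$, we assume that each member of $\cC$ gives distinct colors to consecutive vertices.

A \emph{cap} is a loopless graph obtained from $R$ by identifying vertices along arcs and adding edges and at most one vertex, all within the disk and without crossings. It is a \emph{cap for $\cC$} if each of its 4-colorings induces a member of $\cC$. The following is essentially due to Birkhoff; compare \cite[Section 13.1]{near}.

\begin{lem}\label{lem:cap}
Either $\cC$ has a cap, or $|R|=5$ and $\cC$ consists of all proper colorings of the 5-cycle on $R$ that use four colors.
\end{lem}

\begin{proof}
Let $|R|\le4$ and $\phi\in\cC$. Identify consecutive vertices of the same color. If at most three vertices remain, then they have distinct colors, and joining them pairwise gives a cap.

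Otherwise $\phi$ properly colors a 4-cycle $v_1v_2v_3v_4$. Take a pairing with the colors of $v_1,v_3$ in one pair and those of $v_2,v_4$ in the other. The corresponding partition is non-crossing, so we may assume that $\{v_1\}$ is a part. Swapping it changes whether $v_1$ and $v_3$ have the same color. Hence we get a cap from the 4-cycle by identifying $v_2$ and $v_4$ if $\phi(v_2)=\phi(v_4)$, and joining them otherwise.

Now let $|R|=5$, and let $e_0,\dots,e_4$ be the edges of the 5-cycle. View the colors as elements of $\ZZ_2^2$ and label each edge by the sum of its two colors. The labels are non-zero and sum to zero, so one label occurs three times and the other two occur once, say on $e_i$ and $e_j$. The unordered pair $ij$ is the \emph{type} of the coloring. It determines the coloring up to a permutation, and only three colors are used exactly when $i$ and $j$ are consecutive. Let $\cT$ be the set of types in $\cC$. We claim:
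\begin{quote}
If $ij\in\cT$, then $ij'\in\cT$ for one of the two neighbors $j'$ of $j$ in the cyclic order of $\ZZ_5\setminus\{i\}$.
\end{quote}
Indeed, pair the two colors on $e_i$. The ends of $e_i$ lie in one part, since otherwise a swap would give them the same color. Regarding them as one vertex, we have four vertices that alternate between the two pairs. Two opposite ones are parts by themselves, and one of these lies on $e_j$. Swapping it exchanges the labels of $e_j$ and $e_{j'}$.

If $\cT$ has no consecutive pair, then the claim shows that it has all five non-consecutive pairs. If it has all five consecutive pairs, then the wheel is a cap. Otherwise we may assume that $01\in\cT$ and $04\notin\cT$, and so $02\in\cT$. If $12\in\cT$, then identifying the ends of the path $e_3e_4$ in the 5-cycle gives a cap, as it allows only the types $01,02,12$. If $12\notin\cT$, then the claim gives $14,24\in\cT$. Now the 5-cycle with chords joining the ends of $e_4e_0$ and the ends of $e_1e_2$ is a cap, as it allows only $01,02,14,24$.
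\end{proof}

\begin{lem}\label{lem:disk}
Let $A$ be a graph drawn in a disk and meeting the boundary exactly in $R$, with no edge between two vertices of $R$. If $|R|=5$, assume that no vertex is adjacent to all of $R$. Then $A$ has a 4-coloring whose restriction to $R$ belongs to $\cC$.
\end{lem}

\begin{proof}
If $\cC$ has a cap, attach it outside the disk and apply the 4CT. Otherwise $|R|=5$. Add the 5-cycle on $R$ to $A$. By Lemma~\ref{lem:cap} it suffices to find a 4-coloring that uses four colors on $R$.

Triangulate the disk using new vertices, so that no new edge joins two old vertices and no new vertex is adjacent to all of $R=\{v_0,\dots,v_4\}$. Attach the M\"obius band formed by the five triangles $v_iv_{i+1}v_{i+3}$. This gives a simple triangulation $\Theta$ of the projective plane. Call a labeling of edges by the non-zero elements of $\ZZ_2^2$ \emph{good} if every face sees all three labels. On a triangulated disk, the good labelings are exactly those obtained from 4-colorings by taking sums.

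Delete the vertices inside all contractible triangles of $\Theta$. The dual of the resulting triangulation $\Theta'$ is cyclically 4-edge-connected, since a cut of at most three edges corresponds to a contractible triangle, which is now a face. Each $v_i$ survives, because it lies on the non-contractible triangle $v_iv_{i+1}v_{i+2}$. If the dual were the Petersen graph, then $\Theta'$ would be $K_6$ and its sixth vertex would be adjacent to all of $R$. So $\Theta'$ has a good labeling by Theorem~\ref{thm:proj}, and it extends to $\Theta$ by the 4CT.

This labeling gives a 4-coloring of the disk. If only three colors appeared on $R$, we could replace the disk by a wheel and get a good labeling of $K_6$ in the projective plane. That would be a 3-edge-coloring of the Petersen graph, which does not exist.
\end{proof}

In particular, a connected set $Z$ is reducible if the edges meeting it can be drawn in a disk, with the given orders around the vertices of $Z$, so that $N(Z)$ lies on the boundary and $|N(Z)|\le4$. The ring consists of one edge to each neighbor. Thus \emph{every vertex of degree at most 4 is reducible}.

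Also, \emph{in a plane graph every connected set $Z$ with at most two neighbors is reducible}. If no cycle in $Z$ separates the neighbors, then they lie on a common face of the graph formed by the edges meeting $Z$, and the preceding remark applies. If there is such a cycle, choose a spanning tree containing all but one of its edges, and take two rings of one edge each. A consistent set on a single edge contains all four colors, so the 4CT suffices.

\section{Finding a reducible set in a plane graph}\label{sec:plane}

Let $H$ be a 2-connected plane graph. Its \emph{stellation} $T$ is the triangulation obtained by placing a \emph{dummy} vertex in each face of length at least 4 and joining it to all vertices of the face. The vertices of $H$ are \emph{real}. No two dummies are adjacent, and every edge of $T$ between real vertices is an edge of $H$.

\begin{lem}\label{lem:stellation}
Suppose that every triangle of $H$ bounds a face. Then each of the following contains a set that is reducible in $H$:
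\begin{itemize}
\item[(i)] an induced configuration from $\cD$ in $T$ that has a real vertex;
\item[(ii)] an open side of an obstructing cycle of $T$, if this side has a real vertex;
\item[(iii)] the open annulus between $C_1$ and $C_3$, where $C_1,C_2,C_3$ are pairwise non-touching obstructing cycles of $T$ and $C_2$ separates $C_1$ from $C_3$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $Y$ be the configuration, let $Q$ be the surrounding cycle of its free completion, and let $Z$ be a component of the real vertices of $Y$. For each vertex of $Q$ that is adjacent to $Z$ and has a real image, take one of its edges to $Z$. These edges form a ring whose order agrees with $Q$, and every vertex of $N(Z)$ is an end.

Given $U$ and a consistent set $\cC$ as in Definition~\ref{dfn:red}, view the members of $\cC$ as partial colorings of $Q$. They are proper on $Q$, since edges between real vertices belong to $H$. Let $\cC'$ be the set of all their extensions to proper colorings of $Q$. It is non-empty, and we claim that it is consistent.

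Given a member of $\cC'$ and a pairing, take the partition supplied by $\cC$ and add the other vertices of $Q$ as singletons. Then merge two parts whenever they contain consecutive vertices with colors from the same pair. Merging parts that contain consecutive vertices creates no crossing. Swapping a union of the resulting parts keeps the coloring proper and keeps its restriction in $\cC$. This proves the claim. By D-reducibility a member of $\cC'$ extends to $Y$, and in particular to $Z$.

For (ii) and (iii), note that no real vertex is adjacent to all five vertices of a real obstructing 5-cycle. Otherwise the five triangles would be faces, and that vertex would be alone on its side. So Lemma~\ref{lem:disk} applies to any set of real vertices on an obstructing cycle.

(ii) Let $Z$ be a component of the real vertices on this side. Take one edge to each neighbor as the ring, and apply Lemma~\ref{lem:disk}.

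(iii) If $C_2$ has a chord in $T$, then one of the two shorter cycles through the chord still separates $C_1$ from $C_3$. So we may assume that $C_2$ is chordless; we no longer need it to be obstructing. Replace each dummy of $C_2$ by a path along its face. Since the cycles do not touch, this gives a closed real walk that goes once around the open annulus. It contains a cycle separating $C_1$ from $C_3$.

Among the real vertices in the open annulus, let $Z$ be the component containing this cycle. Choose a spanning tree with all but one edge of the cycle. For $j=1,3$, take as a ring one edge to each neighbor of $Z$ on $C_j$. This is a frame.

Let $U\subseteq N(Z)$ be given, with consistent sets $\cC_j$ on $U_j=U\cap V(C_j)$ for $j=1,3$. Let $R$ be the set of real vertices of $C_2$. Let $A_j$ be the subgraph of $H$ induced by $U_j$, $R$, and the real vertices between $C_j$ and $C_2$, without the edges inside $U_j$. Let $\cC$ be the set of restrictions to $R$ of those 4-colorings of $A_1$ whose restriction to $U_1$ lies in $\cC_1$.

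By Lemma~\ref{lem:disk}, $\cC$ is non-empty. If $|R|=5$, then $\cC$ has a member with only three colors, as we see by first adding to $A_1$ a vertex adjacent to all of $R$. Moreover, $\cC$ is consistent. To see this, take one of these colorings of $A_1$ and a pairing. Connect each part of the partition supplied by $\cC_1$ by a tree, with the trees disjoint and drawn beyond $C_1$. Together with the Kempe chains of $A_1$, they form disjoint connected sets in a disk bounded by $C_2$. These induce a non-crossing partition of $R$, and any union of them can be swapped.

By Lemma~\ref{lem:cap}, $\cC$ has a cap. Remove from $A_3$ the edges inside $R$, attach the cap, and apply Lemma~\ref{lem:disk} with $\cC_3$. The resulting coloring of $R$ is in $\cC$, so it extends to $A_1$. Together the two colorings are as required.
\end{proof}

\begin{lem}\label{lem:local}
There is a constant $a$ with the following property. Let $H$ be a connected plane graph in which every triangle bounds a face. Let $f$ be the number of faces bounded by 4-cycles, and let $P\subseteq V(H)$. If $|V(H)|>a(|P|+f)$, then $H$ has a reducible set disjoint from $P$.
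\end{lem}

\begin{proof}
Suppose not. Then every connected set with at most two neighbors meets $P$; in particular, $P\ne\emptyset$.

We first make $H$ 2-connected. Each endblock has a vertex of $P$ that is not a cut-vertex, so the block tree has at most $|P|$ leaves. A block with exactly two cut-vertices meets $P$ or is a single edge, and all vertices of degree 2 are in $P$. Hence, along a path of degree-2 nodes in the block tree, one of any two consecutive blocks meets $P$. It follows that there are $O(|P|)$ blocks.

While there is a cut-vertex, take two consecutive neighbors $u,w$ of it in different blocks. Add a path $uxw$ through their common face, where $x$ is new, and add $u,x,w$ to $P$. This lowers the number of blocks and keeps all triangles facial. It does not affect the reducibility of sets disjoint from the new $P$. In total, $|P|+f$ grows by a constant factor.

Now let $T$ be the stellation. Mark the vertices of $P$ and the dummies of degree 4, and let $\mu$ be the number of marked vertices. If $a$ is large enough, then Theorem~\ref{thm:near} gives more than $5\mu$ non-touching configurations or cycles in $T$. More than $4\mu$ of them have no marked vertex.

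An unmarked configuration is not a single dummy, so it has a real vertex, and Lemma~\ref{lem:stellation}(i) gives a contradiction.

Unmarked cycles cut the sphere into regions. The regions are the nodes of a tree whose edges are the cycles. Suppose that a leaf region has no marked vertex. If it had no real vertex, then its vertices would be dummies of degree at least 5 with all their neighbors on the bounding cycle. That cycle would be a 5-cycle with two vertices on one side, both adjacent to all five of its vertices, which is impossible. So Lemma~\ref{lem:stellation}(ii) gives a contradiction.

Hence every leaf region has a marked vertex. Then at most $2\mu$ regions have a marked vertex or have degree other than 2, and their degrees sum to at most $4\mu$. So some cycle lies between two unmarked regions of degree 2, and Lemma~\ref{lem:stellation}(iii) gives a contradiction.
\end{proof}

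\section{Finding a linear number of reducible sets on a surface}\label{sec:many}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $\delta=1/(32a)$. If $H$ has at least $\delta m$ vertices of degree at most 4, then we greedily choose $\delta m/5$ non-adjacent ones and are done. Assume that it has fewer.

Consider a facial walk of $H$ that is a 4-cycle, and its disk from (P1). If the walk runs inside the disk, then the disk is a face of the prepared graph, since $H$ is induced, and (P2) applies. If it runs outside, then its vertices have degree at most 3 in $H$. In both cases the walk has a vertex of degree at most 4. So there are at most $4\delta m$ such walks.

The expansion $H^\circ$ has $O(m)$ nodes. By Lemma~\ref{lem:division}, if $r$ and $C_0$ are large enough, we can delete at most $\delta m$ of its edges so that each component has at most $r$ nodes. Contract what remains of the paths that represent vertices, and call the resulting components \emph{pieces}. A vertex of $H$ may now have several copies. A copy is \emph{protected} if it contains an end of a deleted edge. An unprotected vertex has only one copy and keeps all its edges.

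There are at most $2\delta m$ protected copies. Each deleted edge creates at most two new facial walks, so at most $6\delta m$ facial walks of the pieces are 4-cycles. Every triangle of a piece comes from a triangle of $H$, and is therefore facial.

Discard the pieces whose own surface is not the sphere. There are at most $g$ of them, so they have at most $m/4$ vertices if $C_0\ge4r$. Also discard the pieces that fail the inequality of Lemma~\ref{lem:local}, with $P$ the set of their protected vertices. They have at most $8a\delta m=m/4$ vertices. At least $m/(2r)$ pieces remain. Each has a reducible set of unprotected vertices, which we find by exhaustive search in constant time.

These sets do not touch in $H$. They are reducible in $H$ with the same frames. Indeed, they have the same incident edges in the same order, and a ring coloring that is proper in $H$ is proper in the piece and agrees on copies of the same end.
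\end{proof}

\section{Preparing the graph}\label{sec:prepare}

\begin{proof}[Proof of Lemma~\ref{lem:width}]
While some component has a non-contractible cycle of length at most 8, delete its vertices. Such a cycle can be found in linear time \cite{CCL}. Cutting along it and gluing in disks gives either one surface of smaller Euler genus, or two surfaces whose Euler genera are positive and sum to the old one. Hence $\sum_i\max\{2g_i-1,0\}$ decreases, where the $g_i$ are the Euler genera of the own surfaces of the components. So we delete at most $2g$ cycles.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prepare}]
Every cycle of length at most 4 bounds a disk, which is unique because the surface is not the sphere.

\emph{Emptying the disks.}
First delete the vertices inside the disks of triangles. A triangle with a vertex inside such a disk is contained in it, so the boundaries of the maximal disks survive. Now every triangle is a face. Hence a 4-cycle with a vertex inside its disk has no chord.

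Next delete the vertices inside the disks of 4-cycles. Let $D$ be a maximal disk of this kind that has a vertex inside. No path of length 2 outside $D$ joins opposite vertices of its boundary, since this would give a larger disk. Suppose that a chordless 4-cycle has a vertex $x$ inside $D$ and a vertex $y$ outside $D$. Then $x$ and $y$ are opposite on this cycle, and its other two vertices are non-adjacent vertices on the boundary of $D$. This gives a forbidden path through $y$. So again the boundaries of the maximal disks survive.

Let $I$ be the set of all deleted vertices. A triangle that loses a vertex in the second stage lies in one of the maximal disks $D$. So the components of $G[I]$ are as required, and $G-I$ satisfies (P1).

\emph{Adding diagonals.}
Consider the faces bounded by 4-cycles $abcd$, one at a time. Add the diagonal $ac$ if the current graph has no path of length at most 3 from $a$ to $c$ avoiding $b$ and $d$. If there is such a path, add $bd$ under the symmetric condition. If both tests fail, add nothing.

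A new cycle of length at most 4 through $ac$ contains $b$ or $d$. It is therefore a new triangular face, or it bounds the union of such a face and an old triangle. So (P1) is preserved.

To prove (P2), let $abcd$ be a face that got no diagonal. In the final graph there are paths of length at most 3 from $a$ to $c$ and from $b$ to $d$, each avoiding the other two corners. Close the first path through the face. The resulting curve is homotopic to a closed walk of length at most 8 in $G$. So it is contractible, and it separates $b$ from $d$. Thus the two paths share an inner vertex $x$.

By symmetry, $x$ follows $a$ on the first path and follows $b$ on the second. The triangle $abx$ is a face, so $ab$ is the only edge in one of the two angles at $a$ between $ax$ and $ad$. The part of the second path from $x$ to $d$ forms with $a$ a cycle of length at most 4 that avoids $b$. By (P1), the disk of this cycle contains the other angle, and this angle contains at most one edge. Hence $a$ has degree at most 4.

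\emph{Linear time implementation.}
Chiba and Nishizeki \cite{CN} list all triangles in linear time. In the same time they list triples $(u,v,S)$ of total size $O(n)$, where $S$ consists of common neighbors of $u$ and $v$, such that every 4-cycle is $uxvy$ for some triple and some $x,y\in S$. If this cycle bounds a maximal disk, then $x$ and $y$ are consecutive in $S$ in the order around $u$. So, after a radix sort, we have $O(n)$ candidate cycles in each stage.

For each candidate whose vertices are still present, search its two sides at equal speed until one is exhausted. Euler's formula tells which side is the disk, and we delete the vertices inside it. The time is proportional to one plus the number of deleted vertices.

For the diagonals we use a data structure of Dvo\v{r}\'ak, Kr\'al', and Thomas \cite{DKT}. Its input is a graph drawn in a fixed surface with a bounded number of crossings per edge. After linear preprocessing, edges can be switched on and off, vertices can be marked, and a fixed existential first-order sentence can be tested, each in constant time. We apply it to $G-I$ with both diagonals drawn in each 4-face.
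\end{proof}

\section{Kempe changes on a surface}\label{sec:kempe}

\begin{lem}\label{lem:cross}
Let $z_1,\dots,z_m$ be distinct vertices of a multigraph in a surface of Euler genus $g$. For each $i$, let $\alpha_i$ and $\beta_i$ be cycles that meet only in $z_i$ and cross there. Suppose that each of these cycles has at most one further vertex, and that this is none of the $z_j$. Then $m\le4g$.
\end{lem}

\begin{proof}
Call each vertex other than the $z_j$ left or right, independently at random. With probability at least $1/4$, the further vertex of $\alpha_i$, if any, is left and that of $\beta_i$, if any, is right. Fix a choice for which this holds for at least $m/4$ indices. For distinct such indices, $\alpha_i$ and $\beta_j$ are disjoint. So the matrix of their intersection numbers modulo 2 is the identity matrix, and these $\alpha_i$ are linearly independent in $H_1(\Sigma;\ZZ_2)$.
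\end{proof}

Fix a layered graph in a surface of Euler genus $g\ge1$. A \emph{state} is a proper 4-coloring of the core and some of the clusters. The other clusters are \emph{holes}.

Each cluster has a \emph{table} of partial colorings of its upper neighbors, each stored with an extension to the cluster. The table has an entry for every choice of $U$ and of consistent sets in Definition~\ref{dfn:red}. At most $5^{18}$ entries are needed. A hole is \emph{ready} if the current partial coloring of its upper neighbors is in its table.

\paragraph{Mixing.}
A \emph{random Kempe change} for a given pairing swaps each chain independently with probability $1/2$. Let $t=4^{18}$, and choose a constant $s$ such that $3s+1$ is a power of two and
\begin{equation}\label{eq:s}
3t\,(3s+1)^t\cdot2^{18}\,(1-2^{-18})^s\le\tfrac14.
\end{equation}
Let $\Phi_0$ be the list containing only the current coloring. To get $\Phi_{i+1}$ from $\Phi_i$, append, for each member and each of the three pairings, the results of $s$ independent random Kempe changes. The list $\Phi_t$ has constant length $k=(3s+1)^t$. Finally, each component of the colored subgraph independently takes its colors from a uniformly random member of $\Phi_t$. We call this whole procedure \emph{mixing}.

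\begin{lem}\label{lem:mix}
Let $q=(48k+4)g$ and $p=k^{-18}/2$. In any state, each hole, with at most $q$ exceptions, is ready after mixing with probability at least $p$.
\end{lem}

\begin{proof}
Throughout, rings are restricted to the edges with a colored end, and the spanning trees of the holes are contracted.

Suppose that a hole has two rings with ends in the same component of the colored subgraph. Contract a spanning tree of each component. Two ring edges then form a cycle that crosses the loop of the frame. By Lemma~\ref{lem:cross} there are at most $4g$ such holes, and we declare them exceptions.

Call a hole \emph{crossed} if, for some member of $\Phi_t$ and some pairing, four edges of one of its rings end alternately in two distinct Kempe chains. For a fixed member and pairing, contract a spanning tree of each chain. Lemma~\ref{lem:cross} shows that this happens at no more than $4g$ holes. So there are never more than $12kg$ crossed holes. Hence at most $48kg$ holes are crossed with probability above $1/4$, and these are the remaining exceptions.

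Let $Z$ be any other hole. At most 18 chains contain ends of its rings. By \eqref{eq:s}, with probability at least $3/4$, each batch of $s$ random Kempe changes realizes every way of swapping these chains. So with probability at least $1/2$ this holds and $Z$ is not crossed. Assume both.

For a ring of $Z$, let $\cC_i$ be the set of its colorings by members of $\Phi_i$. The sets $\cC_0\subseteq\dots\subseteq\cC_t$ are non-empty and have at most $t$ elements, so $\cC_i=\cC_{i+1}$ for some $i<t$. This set is consistent: the Kempe chains give a non-crossing partition, and all its swaps lie in $\cC_{i+1}$.

Since $Z$ is reducible, we can thus choose a member of $\Phi_t$ for each ring so that together they make $Z$ ready. The ends lie in at most 18 components, and no component has ends of both rings. All these components choose the right member with probability at least $k^{-18}$.
\end{proof}

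A \emph{step} consists of the following three actions:
\begin{enumerate}
\item Mix.
\item Color every ready hole from its table.
\item Uncolor every cluster that has an upper neighbor colored in action 2.
\end{enumerate}
After action 2, an edge can be improperly colored only if it joins a newly colored cluster to a cluster in a lower layer. So the result of a step is again a state. A step may create many new holes, but only in layers below that of a ready hole.

\begin{lem}\label{lem:steps}
Repeat steps until there are at most $2q$ holes. If there are $L$ layers and the number of holes never exceeds $M\ge2$, then the expected number of steps is $O(L^{2q+1}\log M)$.
\end{lem}

\begin{proof}
The \emph{signature} of a state is the non-increasing list of the layers of its $2q+1$ highest holes. Let $j$ be its last entry, and let $y>2q$ be the number of holes in layers $j$ and above.

Suppose that some hole in a layer above $j$ is ready, and consider the highest layer with a ready hole. The number of holes drops in this layer and is unchanged in all higher layers. So the process ends or the signature decreases lexicographically.

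Otherwise no new hole appears in layers $j$ and above, and all ready holes in layer $j$ stay colored. Then the signature does not increase, and $y$ drops by the number of these holes.

Let $y'$ be the value of $y$ after the step if the process goes on with the same signature, and let $y'=0$ otherwise. In both cases $y-y'$ is at least the number of ready holes among the $y$ holes. By Lemma~\ref{lem:mix},
\[
\mathbb E[y']\le y-p(y-q)\le(1-p/2)\,y.
\]
So each signature lasts $O(\log M)$ steps in expectation. There are at most $L^{2q+1}$ signatures, and none returns once it has been left.
\end{proof}

Starting from the state in which only the core is colored, the process ends with probability 1. This proves {\bf Theorem~\ref{thm:extend}}, and hence the first statement of Theorem~\ref{thm:main}.

\section{Implementing a step in sublinear time}\label{sec:fast}

A step is easily done in time linear in the size of the layered graph. We now save a logarithmic factor.

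\begin{lem}\label{lem:fast}
Let $J$ be a layered graph with at most $n$ vertices in a fixed surface, given with its frames, its tables, and a state. After $O(n)$ preprocessing, we can perform each step, and count the holes, in $O(n/\log n)$ time. The final state can be read in $O(n)$ time.
\end{lem}

\begin{proof}
Each node of $J^\circ$ carries a label of $O(1)$ bits. It holds the colors of its vertex in the colorings under consideration and in the entries of its table. It also records which incident edges represent a vertex, lie inside a cluster, or belong to a ring, and at which position. One node of each cluster is flagged. We use three operations:
\begin{itemize}
\item[(O1)] Replace each label by a fixed function of itself and a fresh random bit.
\item[(O2)] Given a subgraph of $J^\circ$, recorded at both ends of each edge, and one bit at each node, tell each node the parity of the bits in its component.
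\item[(O3)] Count the nodes at which a given bit is set.
\end{itemize}
With (O2), a node can read a bit across an edge of $J$, and one node can send a bit to its whole cluster. Applied to random bits, (O2) gives an independent random bit to every Kempe chain, or to every component of the colored subgraph. Hence a step consists of $O(1)$ operations.

\emph{Regions and cells.}
Let $b=\lfloor\kappa\log n\rfloor$ for a small constant $\kappa>0$. Apply Lemma~\ref{lem:division} twice, with size bounds $\log^2n$ and $b$. The ends of edges deleted in either division are \emph{terminals}, and those from the first division are \emph{outer terminals}. There are $O(n/\sqrt{\log n})$ terminals and $O(n/\log n)$ outer terminals.

After both sets of edges are deleted, at most $g$ components are non-planar. Delete their edges as well and make their nodes terminals. Group the components of the first division into $O(n/\log^2n)$ \emph{regions} of at most $\log^2n$ nodes. Within the regions, group the final components into $O(n/\log n)$ \emph{cells} of at most $b$ nodes.

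A cell is a planar graph, so it has a code of $O(b)$ bits that can be computed in linear time \cite{Tur}. We store its labels in one word, in the order of the nodes given by the code. For small $\kappa$, an index of $O(b)$ bits has at most $\frac12\log n$ bits, so all the lookup tables below can be built in $o(n)$ time. Operations (O1) and (O3) take one lookup per cell.

\emph{Operation (O2).}
One lookup per cell produces a record for each of its terminals. The record names the first terminal in the same component within the cell, and the record of that first terminal holds the parity of the component. We number terminals within their region, so a record has $O(\log\log n)$ bits and $\Theta(\log n/\log\log n)$ records fit in a block of $b$ bits. We concatenate these packed records for each region.

A region with $m$ terminals is now described by a graph with $O(m)$ edges on its terminals. Its components and their parities can be computed by hooking and pointer jumping, using $O(\log^2m)$ sorts and scans of $O(m)$ records \cite{CGG}. One lookup scans or sorts a block, or merges two sorted blocks. With merge sort, the time for the region is therefore $(1+m/\log n)(\log\log n)^{O(1)}$. The total over all regions is
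\[
\bigl(n/\log^2n+n/\log^{3/2}n\bigr)(\log\log n)^{O(1)}=o(n/\log n).
\]

What remains is a graph of size $O(n/\log n)$ on the outer terminals. We unpack it and search it directly. The resulting parities are passed back to all terminals by further sorts and scans within the regions. One more lookup per cell, with one extra bit per terminal in the index, passes them to all nodes.
\end{proof}

\section{The overall algorithm}\label{sec:overall}

We follow Section~\ref{sec:existence}, with $g$ fixed and $n$ large. Lemmas~\ref{lem:width} and~\ref{lem:prepare} take linear time, and planar components are colored by Theorem~\ref{thm:linear}. The layers of $G'$ are found in linear time, since the graph shrinks by a factor $1-\eps$ in each round. Their clusters have constant size, so each table is found in constant time.

Lemma~\ref{lem:steps} allows too many steps to be applied to all these layers at once. We therefore split them in two, and make three runs in all. The holes left by the first two runs are added to $X$.

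\paragraph{The upper layers.}
Let $\ell=(\log n)^{2q+2}$, and choose $L_0=O(\log\log n)$ so that the layers above $L_0$ have at most $n/\ell$ vertices. Let $\Delta=(19^{L_0}\ell)^2=(\log n)^{O(1)}$. Lemma~\ref{lem:division} gives a set $P$ of $O(n/\sqrt\Delta)$ vertices such that each component of $G'-P$ has at most $\Delta$ vertices.

Let $K$ be the smallest union of clusters that contains the layers above $L_0$ and the clusters meeting $P$, and is closed under taking upper neighbors. Each cluster has at most 18 upper neighbors, so
\[
|K|\le n/\ell+19^{L_0}r|P|=O(n/\ell).
\]
The graph $G'[K]$ is a layered graph with empty core and $O(\log n)$ layers. By Lemma~\ref{lem:steps}, we color all but $2q$ of its clusters in $O(\ell)$ expected steps. Each takes $O(|K|)$ time, so the total is $O(n)$.

\paragraph{The lower layers.}
Now the colored part of $K$ is the core, and the clusters outside $K$ lie in $L_0$ layers. Each of them touches at most $\Delta$ others. Give a cluster in layer $i$ the weight $(2\Delta)^i$, and let $W$ be the total weight of the holes. A ready hole causes clusters of at most half its own weight to be uncolored. So a step decreases $W$ by at least half the weight of the ready holes.

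Let $M=2q(2\Delta)^{L_0}$, and note that $\log M=O((\log\log n)^2)$. While $W>M$, the exceptions in Lemma~\ref{lem:mix} have at most half of the weight, so a step multiplies $W$ by at most $1-p/4$ in expectation. Initially $W\le nM$. Hence $W\le M$ after $O(\log n)$ expected steps.

From then on there are never more than $M$ holes. By Lemma~\ref{lem:steps}, we get down to $2q$ holes in a further $O(L_0^{2q+1}\log M)=o(\log n)$ expected steps. By Lemma~\ref{lem:fast}, this run takes $O(n)$ expected time.

\paragraph{The components of $G[I]$.}
Each of these clusters has one ring with at most four edges. We build its table from one 4-coloring for each subset of the ends and each possible cap, together with all permutations of the colors. This suffices by Lemma~\ref{lem:cap}, and takes linear total time by Theorem~\ref{thm:linear}.

There is only one layer, so Lemma~\ref{lem:steps} gives $O(\log n)$ expected steps, and Lemma~\ref{lem:fast} gives $O(n)$ expected time. We add the neighbors of the remaining holes to $X$ and color these holes by Theorem~\ref{thm:linear}.

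\medskip
Altogether $|X|\le16g+C_0g+4qr+8q$, which is at most $Cg$ for an absolute constant $C$. The expected time is $O(n)$. This completes the proof of {\bf Theorem~\ref{thm:main}}.

\section{Further questions}

Our constant $C$ is enormous, and the proof gives no useful information about the exact number of vertices needed on a small surface such as the torus. For $g>0$ our algorithm is randomized, whereas the planar algorithm of \cite{linear} is deterministic. We also do not know whether deleting $O(g)$ edges, rather than vertices, always suffices.

\end{document}
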